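\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}{Theorem}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}

\title[Infinite Topology and Infinite Measure at Singularities]{Infinite Topology and Infinite Measure at Higher Multiplicity Singularities of Minimal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

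\begin{document}

\begin{abstract}
We construct a three-dimensional area-minimizing current, in a smooth Riemannian metric on $\RR^6$, that is a smooth embedded submanifold in a punctured ball, has a multiplicity two plane as its unique tangent cone at the puncture, and has infinite topology in every neighbourhood of the puncture. Thus the finiteness of topology proved by Chang in dimension two fails in dimension three. The example also answers, in codimension three, the question of De Lellis, Hirsch, Lihn and Spolaor whether a flat singularity of infinite topology can be embedded away from the singular point. The singular set can instead be any closed nowhere dense subset of a line, and the tangent cones can instead be pairs of distinct planes. We also show that the singular set of a stationary integral $n$-varifold in a smooth metric need not have locally finite $\cH^{n-1}$ measure. This happens for hypersurfaces and for three-valued Lipschitz graphs.
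\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The dimension of the singular set of an $n$-dimensional minimal submanifold is now well understood in arbitrary codimension. For an area-minimizing current it is at most $n-2$ (Almgren, \cite{almgren}). Moreover the singular set is countably $(n-2)$-rectifiable, and the tangent cone is unique at $\cH^{n-2}$-almost every point (\cite{dms}, \cite{kw} and their companion papers). For a stationary integral varifold in Euclidean space, the bound $n-1$ is the main result of the recent preprint \cite{openai}. Finer conclusions, such as finiteness of the topology or of the measure of the singular set, are known under further hypotheses. A two-dimensional area-minimizing current in a smooth metric is locally a finite union of branched discs (Chang, \cite{chang}; De Lellis--Spadaro--Spolaor, \cite{dss}). A singularity with a multiplicity one tangent cone whose link is smooth is topologically conical (Simon, \cite{simon83}). The quantitative strata have finite measure (Naber--Valtorta, \cite{nv}). Becker-Kahn (\cite{bk}) proved that a stationary two-valued Lipschitz graph near a pair of planes with an axis of dimension at most $n-2$ splits into two smooth submanifolds, and that near four half-planes its singular set lies in a $C^{1,\alpha}$ hypersurface. Becker-Kahn, Minter and Wickramasekera (\cite{bkmw}) went on to treat multiplicity two planes, under a hypothesis that excludes necks.

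In the opposite direction, Simon (\cite{simon23}) and Liu (\cite{liu}) constructed stable hypersurfaces and area-minimizing currents, respectively, with fractal singular sets in smooth metrics. Simon's singularities have multiplicity one cylindrical tangent cones, and Liu's are places where smooth sheets meet. The work closest to ours is that of De Lellis, Hirsch, Lihn and Spolaor (\cite{dhls}). For $n\ge3$ they constructed a stationary hypersurface in a smooth metric that has infinite topology near a point with a multiplicity two tangent plane. It is immersed, not embedded, away from that point, and it is not area-minimizing. They ask whether such an example can be embedded away from the singular point, and whether one exists in an analytic metric.

Here we show that neither embeddedness nor the area-minimizing property prevents topology from accumulating at a flat singularity. Precise statements are in Section 1. In outline they are as follows.

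\medskip
\noindent\textbf{Theorem 1.} \emph{In a smooth metric on $\RR^6$, a three-dimensional area-minimizing current can have an isolated singular point at which the tangent cone is a multiplicity two plane and near which the topology is infinite. Any closed nowhere dense subset of a line occurs locally as a singular set consisting entirely of points with these last two properties.}

\medskip
\noindent\textbf{Theorem 2.} \emph{The same is true with a pair of multiplicity one planes meeting along a line in place of the multiplicity two plane.}
\medskip

By Chang's theorem, three is the least possible dimension. We know of no earlier example of an isolated singularity of an area-minimizing current with infinite topology, whatever its tangent cone. Since the singular set may have positive length, finiteness of topology cannot be added to the results of \cite{dms,kw} even at almost every singular point. Theorem 2 shows that, in a smooth metric, minimizing area does not give the splitting that the graph hypothesis gives in \cite[Theorem 1]{bk}.

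The proof starts from two special Lagrangian graphs that meet along a line. An explicit perturbation, vanishing to infinite order on the intended singular set, breaks the line into a sequence of transverse crossings. Each crossing is then replaced by a very small Lawlor neck. Both operations are exact in the Euclidean metric wherever the two sheets are close, so errors arise only where the sheets are comparatively far apart. There we restore the calibration, using the fact that the special Lagrangian form in $\RR^6$ has an open orbit. The scheme of cutting off an exact solution and repairing the metric is that of \cite{simon23,liu,dhls}, and the idea of accumulating necks along a line of contact comes from \cite{dhls}. The neck gluing is a local form of results of Butscher (\cite{butscher}) and Joyce (\cite{joyce}); we prove the version that we need.

A related construction shows that, in smooth metrics, the dimension bound for stationary varifolds has no counterpart for measure.

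\medskip
\noindent\textbf{Theorem 3.} \emph{For every $n\ge2$ there is a stationary integral $n$-varifold in a smooth metric whose singular set has infinite $\cH^{n-1}$ measure in every neighbourhood of a point. It can be a hypersurface, or a three-valued Lipschitz graph in codimension two.}
\medskip

All our metrics are Euclidean to infinite order at the points in question, but they are not analytic. The analytic case remains open, as does the embedded problem of \cite{dhls} in codimension one. We also do not decide whether the singular set of an area-minimizing current has locally finite $\cH^{n-2}$ measure.

\section{Notation and Main Theorems}

\subsection{Basic Notation}
We write $g_0$ for the Euclidean metric, $B_\rho(Y)$ for an open ball of the ambient space and $B^3_\rho(x)$ for an open ball of $\RR^3$. The multiplicity one current and varifold of a submanifold $M$ are $\cur M$ and $|M|$. A point of the support is \emph{singular} if the support is not a smooth embedded submanifold near it.

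Fix a smooth function $\chi:\RR\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[3/4,\infty)$.

Let $\delta$ be a bounded positive function on a set $W$. A smooth function on $W$ is \emph{moderate} if each of its derivatives, including that of order zero, is $O(\delta^{-N})$ for some $N$ depending on the order. It is \emph{negligible} if each derivative is $O(\delta^N)$ for every $N$. The product of a negligible function and a moderate one is negligible, and so is a smooth function of negligible functions that vanishes at $0$. A family depending on $\lambda$ is \emph{negligible of size $|\lambda|$} if all the implied constants are $O(|\lambda|)$.

\subsection{Handles}
An oriented three-dimensional submanifold $M$ \emph{has infinitely many handles near} $Y$ if, for each $\rho>0$, the set $M\cap B_\rho(Y)$ contains disjoint embedded two-spheres $S_1,S_2,\dots$ and loops $\ell_1,\ell_2,\dots$ whose intersection numbers are $\ell_i\cdot S_j=\delta_{ij}$. The loops are then linearly independent in $H_1(M)$ and the spheres in $H_2(M)$. Hence the first and second Betti numbers of $M\cap U$ are infinite for every neighbourhood $U$ of $Y$.

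\subsection{Special Lagrangian Graphs}
Identify $\RR^6$ with $\CC^3$, with points $Z=x+ip$, complex structure $J$ and K\"ahler form $\omega=\langle J\cdot,\cdot\rangle$. Put
\[
\Omega=dZ_1\wedge dZ_2\wedge dZ_3,\qquad \psi_0=\re\Omega,\qquad P=\{p=0\}.
\]
We identify $\RR$ with the $x_3$-axis of $P$. A point $x+ip$ is said to lie \emph{over} $x$.

The form $\psi_0$ has comass one. It calibrates, with a suitable orientation, exactly those three-dimensional submanifolds on which $\omega$ and $\im\Omega$ vanish (\cite{hl}). These are called \emph{special Lagrangian}, and we always orient them by $\psi_0$.

For a function $u$ on an open subset of $\RR^3$, the graph $\Gamma(u)=\{p=\nabla u(x)\}$ is Lagrangian. Its \emph{phase} is
\[
\theta=\arg\det(I+iD^2u),
\]
and it is special Lagrangian if $\theta=0$. This is the case when $u$ is a harmonic function of two of the variables, since $D^2u$ then has eigenvalues $\mu,-\mu,0$.

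\subsection{Main Results}
In the first two theorems, $K\subset\RR$ is closed, nowhere dense, and unbounded above and below. The last condition is no restriction locally. The choice $K=\ZZ$ gives an isolated singularity at the origin.

\begin{theorem}\label{one}
Let $k\ge0$ and $\epsilon>0$. There exist a smooth metric $g$ on $\RR^6$, a smooth closed three-form $\psi$ of comass one for $g$, and a locally integral three-dimensional current $T$ with $\partial T=0$, such that the following hold.
\begin{enumerate}
\item $\|g-g_0\|_{C^k(\RR^6)}<\epsilon$, and $g-g_0$ vanishes to infinite order on $K$.
\item $T$ is calibrated by $\psi$. In particular it is area-minimizing for $g$.
\item $\sing T=K$, and $T=\cur M$, where $M=\spt T\setminus K$ is a connected smooth embedded submanifold.
\item $M$ has infinitely many handles near each point of $K$.
\item At each point of $K$ the tangent cone of $T$ is unique and equals $2\cur P$.
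\end{enumerate}
\end{theorem}

\begin{theorem}\label{two}
Theorem \ref{one} remains true if, in \textup{(5)}, the cone $2\cur P$ is replaced by $\cur P+\cur{P'}$, where $P'$ is the special Lagrangian plane $\{p=(x_1,-x_2,0)\}$, which meets $P$ along the $x_3$-axis.
\end{theorem}

For the third theorem, let $e_1,e_2,\dots$ be the standard basis of $\RR^{3+l}$, where $l\ge0$, and let $\Pi$ be the span of $e_1$ and $e_2$. Let $\nu_0,\dots,\nu_m$ be distinct unit vectors orthogonal to $e_1$ such that
\begin{equation}\label{book}
\nu_0+\dots+\nu_m=0,\qquad \nu_0=e_2,\qquad \nu_j\ne-e_2\ \text{ for all }j.
\end{equation}

\begin{theorem}\label{three}
In a ball about $0\in\RR^{3+l}$ there exist a smooth function $\varphi$, vanishing to infinite order at $0$, and smooth embedded surfaces $\Sigma_0,\dots,\Sigma_m$ with a common boundary through $0$, such that the following hold.
\begin{enumerate}
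\item $\Sigma_j$ is tangent at $0$ to the half-plane $\{se_1+t\nu_j:t\ge0\}$.
\item $V=|\Pi|+\sum_j|\Sigma_j|$ is stationary for the metric $e^{2\varphi}g_0$.
\item $\cH^1(\sing V\cap B_\rho(0))=\infty$ for every $\rho>0$.
\item The origin is a limit of singular points at which the tangent cone is $2|\Pi|$.
\end{enumerate}
\end{theorem}

Higher-dimensional examples follow by taking products.

\begin{corollary}\label{corone}
Let $n\ge3$. In every codimension at least three there is an $n$-dimensional area-minimizing current, in a smooth metric, whose singular set has positive $\cH^{n-2}$ measure and has the following property. At every singular point the unique tangent cone is a multiplicity two plane, and the regular part has infinite first Betti number in every neighbourhood of the point.
\end{corollary}

\begin{corollary}\label{cortwo}
Let $n\ge2$. There is a stationary integral $n$-varifold, in a smooth metric near $0\in\RR^{n+1}$, such that in every neighbourhood of $0$ the singular set has infinite $\cH^{n-1}$ measure and the set of singular points with a multiplicity two tangent plane has infinite $\cH^{n-2}$ measure. In $\RR^{n+2}$ there is such a varifold that is the graph of a three-valued Lipschitz function.
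\end{corollary}

\section{Calibrating a Perturbed Sheet}

In this section we show that a Lagrangian graph with small phase is calibrated by a small exact perturbation of $\psi_0$. The first lemma says that any such perturbation is a calibration for some metric.

\begin{lemma}\label{metric}
There are a neighbourhood $\cO$ of $\psi_0$ in $\Lambda^3(\RR^6)^*$ and a smooth map $\psi\mapsto g(\psi)$, from $\cO$ to the inner products on $\RR^6$, such that $\psi$ has comass one for $g(\psi)$, and such that
\[
g(\re(c\,\Omega))=|c|^{2/3}g_0\qquad\text{for all }c\in\CC\text{ close to }1 .
\]
\end{lemma}

\begin{proof}
The orbit of $\psi_0$ under $GL(6,\RR)$ is open, and the elements of its stabilizer near the identity lie in $SL(3,\CC)$ (\cite[Section 2]{hitchin}). So each $\psi$ near $\psi_0$ equals $A^*\psi_0$ for some $A$ near the identity, and
\[
J_\psi=A^{-1}JA,\qquad \Omega_\psi=A^*\Omega
\]
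are well-defined smooth functions of $\psi$. The inner product $g_0+g_0(J_\psi\cdot,J_\psi\cdot)$ is Hermitian for $J_\psi$. Let $g(\psi)$ be its unique positive multiple for which $\Omega_\psi$ has modulus one on unitary bases. Then $(J_\psi,g(\psi),\Omega_\psi)$ is linearly isomorphic to $(J,g_0,\Omega)$, and so $\psi=\re\Omega_\psi$ has comass one. If $\psi=\re(c\,\Omega)$ we may take $A=c^{1/3}I$, which gives the last assertion.
\end{proof}

From now on, to say that an $\cO$-valued form $\psi$ \emph{calibrates} a submanifold means that it does so for the metric $g(\psi)$.

\begin{lemma}\label{repair}
Let $u$ and $\varrho>0$ be smooth functions on an open set $U\subset\RR^3$, and suppose that the phase $\theta$ of $\Gamma(u)$ is smaller in absolute value than a suitable absolute constant. Put
\[
q=p-\nabla u(x),\qquad c=e^{-i\theta}\cos\theta .
\]
There is a smooth two-form $\alpha[u,\varrho]$ over $U$ such that $\psi_0+d\alpha[u,\varrho]$ calibrates $\Gamma(u)$, and whose coefficients have the form
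\begin{equation}\label{coeff}
\chi(|q|/\varrho)\,\re\big((c-1)\,Q(q,D^2u)\big)
\end{equation}
for universal complex polynomials $Q$. In particular, it vanishes over the set $\{\theta=0\}$ and wherever $|q|\ge3\varrho/4$.
\end{lemma}

\begin{proof}
Use $(x,q)$ as coordinates, so that $dZ=(I+iD^2u)\,dx+i\,dq$. The coefficients of $\beta=\re((c-1)\Omega)$ depend only on $x$. Write $\beta=\beta_0+\dots+\beta_3$, where $\beta_j$ has degree $j$ in the $dq$'s. The definition of $c$ gives
\begin{equation}\label{cdet}
c\det(I+iD^2u)=\re\det(I+iD^2u)>0,
\end{equation}
and so $\beta_0=0$. With $E=\sum_a q_a\,\partial/\partial q_a$, set
\[
\alpha[u,\varrho]=\chi(|q|/\varrho)\sum_{j=1}^3\frac1j\,\iota_E\beta_j .
\]
Its coefficients have the form \eqref{coeff}. By Cartan's formula, $d\iota_E\beta_j=j\beta_j-\iota_Ed\beta_j$, and the last term vanishes where $q=0$. Hence
\[
\psi_0+d\alpha[u,\varrho]=\re(c\,\Omega)\qquad\text{at each point of }\Gamma(u).
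\]
On the Lagrangian tangent plane of $\Gamma(u)$, the form $c\,\Omega$ is real and positive by \eqref{cdet}. It is therefore $|c|$ times the Euclidean volume form, which is the volume form of $|c|^{2/3}g_0$. Lemma \ref{metric} completes the proof.
\end{proof}

\section{Two Sheets with Infinitely Many Crossings}

Fix an integer $d\ge2$ and put
\[
z=x_1+ix_2,\qquad h(x)=\frac1d\re z^d .
\]
Then $\Gamma(h)$ is special Lagrangian and $|\nabla h|=|z|^{d-1}$. So $\Gamma(h)$ meets $P$ exactly along the $x_3$-axis. We now perturb $P$ over one interval of that axis.

\begin{proposition}\label{cross}
Let $I\subset\RR$ be a bounded open interval and let $k\ge1$. There exist an open set $W'\subset\RR^2\times I$, a smooth function $u_I$ on $\RR^3$ and a smooth two-form $\alpha_I$ on $\RR^6$, both with arbitrarily small $C^k$ norm, such that the following hold.
\begin{enumerate}
\item $u_I$ and $\alpha_I$ vanish to infinite order wherever $x_3\notin I$.
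\item Over $W'$, we have $\alpha_I=0$ and $\Gamma(u_I)$ has phase zero.
\item $\psi_0+d\alpha_I$ calibrates both $\Gamma(h)$ and $\Gamma(u_I)$.
\item Over $\RR^2\times I$ the two graphs meet only over $W'$, and only transversely. The limit points of the set of these crossings are exactly the two endpoints of $I$.
\end{enumerate}
\end{proposition}

\begin{proof}\mbox{}

\step{1}{The perturbation.} Write $I=(a-b,a+b)$ and
\[
\zeta=\frac{x_3-a+ix_1}{b},\qquad s=\re\zeta,\qquad \delta=1-s^2 .
\]
For a small absolute constant $c_0>0$, let
\[
W=\{x_3\in I,\ |z|<c_0b\delta\},\qquad W'=\{x_3\in I,\ |z|<c_0b\delta/2\}.
\]
Consider the function
\[
G(\zeta)=\frac{-1+i\zeta}{1-\zeta^2},\qquad G'(\zeta)=\frac{i(1+\zeta^2)-2\zeta}{(1-\zeta^2)^2}.
\]
If $c_0$ is small, then on $W$ we have $\re(1-\zeta^2)\ge\delta/2$, and the numerator of $G'$ has imaginary part at least $1/2$. So $|G'|$ is bounded below, $G'$ has a bounded continuous argument, and $|G'|\le C\delta^{-2}$. It follows that
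\begin{equation}\label{G}
\Big|G(\zeta)-\frac{-1+is}{\delta}\Big|\le\frac{C|x_1|}{b\delta^2}.
\end{equation}
After decreasing $c_0$ we have $\re G\le-1/(2\delta)$ on $W$. Thus $e^G$ is negligible on $W$.

For small $\lambda\in\CC\setminus\{0\}$ put
\[
v_\lambda=\re\big(\lambda e^{G(\zeta)}\big),\qquad u_I=\chi\Big(\frac{|z|}{c_0b\delta}\Big)v_\lambda\quad\text{on }W,
\]
and $u_I=0$ elsewhere. The cut-off factor is moderate, so $u_I$ is negligible of size $|\lambda|$. The closure of its support meets $\partial W$ only at the endpoints of $I$, and $\delta$ is at most a constant times the distance to those endpoints. Hence $u_I$ is smooth on $\RR^3$, satisfies (1), and tends to zero in $C^\infty$ as $\lambda\to0$. On $W'$ it equals $v_\lambda$, which is a harmonic function of $x_1$ and $x_3$. So its phase vanishes there.

\step{2}{The calibration.} Put $\varrho=\frac14(c_0b\delta/2)^{d-1}$. For small $\lambda$,
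\begin{equation}\label{sep}
|\nabla u_I|\le\varrho\ \text{ on }W,\qquad |\nabla h|\ge4\varrho\ \text{ on }W\setminus W'.
\end{equation}
Let $\alpha_I=\alpha[u_I,\varrho]$ over $W$ and $\alpha_I=0$ elsewhere. The phase of $\Gamma(u_I)$ is negligible of size $|\lambda|$, and $1/\varrho$ is moderate. By \eqref{coeff}, $\alpha_I$ is negligible of size $|\lambda|$. It is supported where $c_0b\delta/2\le|z|\le3c_0b\delta/4$ and $|p|\le2\varrho$. As in Step 1, it is therefore smooth, satisfies (1), and tends to zero in $C^\infty$ as $\lambda\to0$. It vanishes over $W'$, which gives (2).

By \eqref{sep}, $\alpha_I$ vanishes near each point of $\Gamma(h)$ over $\RR^2\times I$. This and Lemma \ref{repair} give (3).

\step{3}{Transversality.} By \eqref{sep}, every crossing over $\RR^2\times I$ lies over $W'$. There, writing $\Phi=\lambda b^{-1}G'e^G$, we have $\Phi\neq0$ and
\begin{equation}\label{F}
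F(x,\lambda):=\nabla h-\nabla v_\lambda=\big(\re z^{d-1}+\im\Phi,\ -\im z^{d-1},\ -\re\Phi\big).
\end{equation}
At a zero of $F$ we must have $z\ne0$. So the second component of $F$ has non-zero gradient in $x$. The derivatives of $F$ in $\lambda$ span the first and third coordinate directions. Thus $0$ is a regular value of $F$ on $W'\times(\CC\setminus\{0\})$. By Sard's theorem, it is a regular value of $F(\cdot,\lambda)$ for almost every $\lambda$. We choose such a $\lambda$, as small as is needed. All the crossings are then transverse, and hence isolated. Since they lie over $W'$, they can accumulate only at the endpoints of $I$.

\step{4}{Existence of crossings.} We look for zeros of $F$ with $x_2=0$ and $x_1>0$. By \eqref{F}, these are the solutions of $\Phi=-ix_1^{d-1}$.

The function $|\Phi|^{1/(d-1)}$ is $|\lambda|^{1/(d-1)}$ times a fixed negligible function. So, for small $\lambda$ and every $x_3\in I$, the map $x_1\mapsto|\Phi|^{1/(d-1)}$ sends $[0,c_0b\delta/4]$ into $(0,c_0b\delta^2/4]$ and has Lipschitz constant at most $1/2$. Its fixed point is a continuous function of $x_3$. This defines a curve in $W'$ along which $|\Phi|=x_1^{d-1}$ and $x_1=O(\delta^2)$. By \eqref{G}, a continuous argument of $\Phi$ along the curve satisfies
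\[
\arg\Phi=\frac{s}{1-s^2}+O(1).
\]
It therefore takes values in $-\pi/2+2\pi\ZZ$ at points arbitrarily close to either end of $I$. Each such point is a crossing.
\end{proof}

\section{Resolving a Crossing}

We use the following theorem of Lawlor (\cite{lawlor}; see \cite[Sections 6 and 9]{joyce}).

\medskip
\noindent\emph{Let $\Pi_1,\Pi_2\subset\CC^3$ be special Lagrangian planes meeting only at $0$. There is a properly embedded special Lagrangian submanifold $N$, diffeomorphic to $S^2\times\RR$, with the following property. Outside a compact set, $N$ is the disjoint union of two normal graphs, over the complements of balls in $\Pi_1$ and $\Pi_2$, of maps $w_i$ satisfying $|D^jw_i(y)|\le C_j|y|^{-2-j}$ for all $j\ge0$.}
\medskip

In general Lawlor's theorem requires the characteristic angles of the two planes to have sum $\pi$. In $\CC^3$ this is automatic. The sum is $\pi$ or $2\pi$, and exchanging the planes exchanges these values.

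\begin{proposition}\label{neck}
Let $L_i=\Gamma(u_i)$, $i=1,2$, be graphs of phase zero over a ball centred at $x_0$. Suppose that they meet only over $x_0$, and that they meet transversely there. For every sufficiently small $r>0$ there is a family $M_t$, for small $t>0$, of special Lagrangian submanifolds properly embedded in $B^3_r(x_0)\times\RR^3$, such that the following hold.
\begin{enumerate}
\item $M_t$ is connected.
\item Over $\mathcal A=\{r/4<|x-x_0|<r\}$, $M_t$ is the union of two graphs $\Gamma(u_{i,t})$, and $u_{i,t}\to u_i$ in $C^\infty(\overline{\mathcal A})$ as $t\to0$.
\item As $t\to0$, $M_t$ converges in Hausdorff distance to the part of $L_1\cup L_2$ over $B_r^3(x_0)$, and the areas converge.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate the crossing to the origin. Let $\Pi_i=T_0L_i$, and let $N$ be as above. Constants may depend on $L_1$, $L_2$ and $N$, but not on the parameters $t$ and $R$ introduced below.

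\step{1}{Straightening the sheets.} Choose linear symplectic coordinates $(y,y')$ in which $\Pi_1=\{y'=0\}$ and $\Pi_2=\{y=0\}$. Near $0$ we have $L_1=\{y'=\nabla f_1(y)\}$, with $f_1$ vanishing to third order. Let $\Upsilon_1(y,y')=(y,y'+\nabla f_1(y))$. Similarly $\Upsilon_1^{-1}(L_2)=\{y=\nabla f_2(y')\}$, and we let $\Upsilon_2(y,y')=(y+\nabla f_2(y'),y')$. Then $\Upsilon=\Upsilon_1\circ\Upsilon_2$ is a local symplectomorphism with $D\Upsilon(0)=I$, and it maps $\Pi_i$ to $L_i$. Consequently the form
\[
\Theta=\Upsilon^*\im\Omega-\im\Omega
\]
vanishes at $0$ and pulls back to zero on $\Pi_1$ and $\Pi_2$. Let $\Theta_t$ be the form whose coefficients at $Z$ are those of $\Theta$ at $tZ$.

For small $R>0$, and $t$ small in terms of $R$, let $N_t=N\cap\{|Z|\le R/t\}$. This is a compact manifold with smooth boundary. In this proof $\rho$ denotes the weight $(1+|Z|^2)^{1/2}$, so that $t\rho\le2R$ on $N_t$.

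\step{2}{The linear problem.} For $Z\in N_t$, let $\mathcal B_Z$ be the intrinsic ball in $N_t$ about $Z$ whose radius is a small fixed multiple of $\rho(Z)$. Divide all lengths on it by $\rho(Z)$. Because $N$ is asymptotically conical, these patches and their boundary portions have uniformly bounded geometry. Define
\[
\|v\|=\sup_Z\rho(Z)^{1/2}\|v\|_{C^{2,1/2}(\mathcal B_Z)},\qquad
\|f\|_*=\sup_Z\rho(Z)^{5/2}\|f\|_{C^{0,1/2}(\mathcal B_Z)} .
\]
Since $N$ is minimal, $\Delta\rho^2=6$, and also $|\nabla\rho^2|^2\le4\rho^2$. Hence
\[
\Delta\rho^{-1/2}\le\Big(-\frac32+\frac54\Big)\rho^{-5/2}=-\frac14\rho^{-5/2}.
\]
By the maximum principle, the solution of $\Delta v=f$ on $N_t$ with $v=0$ on $\partial N_t$ satisfies $|v|\le4\|f\|_*\rho^{-1/2}$. The interior and boundary Schauder estimates on the patches now give
\begin{equation}\label{linear}
\|v\|\le C\|f\|_* .
\end{equation}

\step{3}{Lagrangian deformations.} Let $A$ be the second fundamental form of $N$ and put $\mathsf C(a,b,c)=\langle A(a,b),Jc\rangle$. Since $N$ is Lagrangian, $\mathsf C$ is fully symmetric, and by the Codazzi equation so is $\nabla\mathsf C$. Also $|\nabla^j\mathsf C|\le C_j\rho^{-1-j}$.

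For a tangent vector field $\xi$ on $N$, the map $X=Z+J\xi$ satisfies
\[
DX(a)=a-\mathsf C(a,\xi,\cdot)^\sharp+J\nabla_a\xi .
\]
Let $\sigma=\langle\xi,\cdot\rangle-\frac12\mathsf C(\xi,\xi,\cdot)$. The two symmetries give
\[
X^*\omega(a,b)=(\nabla_b\sigma)(a)-(\nabla_a\sigma)(b)=-d\sigma(a,b).
\]
If $\|v\|$ is small, the algebraic equation $\sigma=dv$ has a unique solution $\xi$ with $|\xi|/\rho$ small, and $\xi=\nabla v+O(|\nabla v|^2/\rho)$. Write $X_v$ for the resulting map. It is Lagrangian. It is also an embedding, because $N$ has a tubular neighbourhood of radius comparable to $\rho$.

\step{4}{The nonlinear problem.} Define $\mathcal F_t$ by
\[
X_v^*(\im\Omega+\Theta_t)=\mathcal F_t(v)\,\mathrm{vol}_N .
\]
The Lagrangian submanifold $\Upsilon(tX_v(N_t))$ is special Lagrangian exactly when $\mathcal F_t(v)=0$. Since $N$ is special Lagrangian, $X_v^*\im\Omega$ vanishes for $v=0$, and its linearization there is
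\[
d\big(\iota_{J\nabla v}\im\Omega\big|_N\big)=\Delta v\,\mathrm{vol}_N .
\]
So we write $\mathcal F_t(v)=\Delta v+e_t+\mathcal R_t(v)$, where $e_t=\mathcal F_t(0)$ and $\mathcal R_t(0)=0$.

As $\Theta(0)=0$, the coefficients of $\Theta_t$ have $C^j$ norm at most $C_jt\rho(Z)$ near $\mathcal B_Z$, in the rescaled coordinates. In those coordinates the ends of $N$ are within $C_j\rho(Z)^{-3}$ of the planes $\Pi_i$ in $C^j$, and $\Theta_t$ pulls back to zero on the planes. Hence $\|e_t\|_{C^{0,1/2}(\mathcal B_Z)}\le Ct\rho(Z)^{-2}$. On the compact part of $N$ this bound is immediate. Therefore
\begin{equation}\label{error}
\|e_t\|_*\le Ct\sup_{N_t}\rho^{1/2}\le Ct^{1/2}.
\end{equation}

On $\mathcal B_Z$, the quantity $\mathcal F_t(v)$ is a smooth function, with uniform bounds, of the point and of the first two rescaled derivatives of $\rho(Z)^{-2}v$. The $C^{2,1/2}$ norm of the latter function is at most $\rho(Z)^{-5/2}\|v\|$. The contribution of $\im\Omega$ to $\mathcal R_t$ is at least quadratic in these derivatives, and the contribution of $\Theta_t$ has a factor $t\rho(Z)\le2R$. Taylor's theorem gives
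\begin{equation}\label{rem}
\|\mathcal R_t(v)-\mathcal R_t(v')\|_*\le C\big(R+\|v\|+\|v'\|\big)\|v-v'\| .
\end{equation}

Fix $R$ small. Let $\Delta^{-1}$ denote the solution operator of Step 2. By \eqref{linear}, \eqref{error} and \eqref{rem}, for a suitable $C'$ and all small $t$ the map
\[
v\mapsto-\Delta^{-1}(e_t+\mathcal R_t(v))
\]
is a contraction of the ball $\{\|v\|\le C't^{1/2}\}$. Its fixed point $v$ solves $\mathcal F_t(v)=0$. This equation is elliptic at $v$, so $v$ is smooth in the interior of $N_t$.

\step{5}{Conclusion.} Fix $0<s<R/4$. For small $t$, divide $N_t$ into the connected core $\{|Z|\le s/t\}$ and two collars. The image of the core under $\Upsilon\circ(tX_v)$ lies in $B_{2s}(0)$ and has area at most $Cs^3$. The collars, scaled by $t$, converge smoothly to $\Pi_i\cap\{s\le|Z|\le R\}$. On them, the scaled displacement $tJ\xi$ is $O(t^3)$ in $C^{1,1/2}$, with a constant depending on $s$. So their images converge in $C^{1,1/2}$ to $\Upsilon(\Pi_i\cap\{s\le|Z|\le R\})\subset L_i$.

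Take $r$ so small that the parts of $L_1$ and $L_2$ over $B^3_{3r}(x_0)$ lie in $\Upsilon(B_{R/2}(0))$. Let $M_t$ be the part of $\Upsilon(tX_v(N_t))$ over $B_r^3(x_0)$. Taking $s$ much smaller than $r$ gives (1), and letting $s\to0$ gives (3).

Over an annulus slightly larger than $\mathcal A$, the images of the collars are Lagrangian graphs. They are gradient graphs, since the annulus is simply connected. Their potentials have phase zero and, after adding constants, converge to $u_i$ in $C^{2,1/2}$. Interior Schauder estimates improve this to smooth convergence on $\overline{\mathcal A}$, which proves (2).
\end{proof}

\section{A Minimal Half-Disc with a Long Nodal Set}

This section prepares the proof of Theorem \ref{three} and is independent of Sections 2--4. Here $z=s+it$ is a complex variable, $w=-iz$, and negligible means with respect to $\delta=|z|$. For small $r_0$ put
\[
D=\{0<|z|<r_0,\ t>-4s^2\},\qquad D'=\{0<|z|<r_0,\ |t|<4s^2\}.
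\]
Using principal branches, define on $D$
\[
f(z)=\exp\big(-w^{-1}-w^{-1/2}\big)\,\sin^2(\log w).
\]
The factor $\exp(-w^{-1})$ is the classical singular inner function of the half-plane, and it is the source of the long nodal set. The second exponential factor makes $f$ smooth at the origin.

\begin{lemma}\label{nodal}
The function $f$ is negligible on $D$. It has double zeros at the points $ie^{-j\pi}$, for all large integers $j$. For every $r\in(0,r_0)$, the set $\{|z|<r,\ t>0,\ \re f=0\}$ has infinite $\cH^1$ measure.
\end{lemma}

\begin{proof}
On $D$ we have $\re w^{-1}=t/|z|^2\ge-4$. For small $r_0$ we also have $|\arg w|\le2\pi/3$, and so $\re w^{-1/2}\ge\frac12|z|^{-1/2}$. Each derivative of $f$ is the exponential factor times a moderate function. This proves the first claim, and the second is clear.

Consider the arc $w=\varrho e^{i\vartheta}$, $|\vartheta|<\pi/2$, where $\log\varrho\notin\pi\ZZ$. The argument of the exponential factor is
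\[
\varrho^{-1}\sin\vartheta+\varrho^{-1/2}\sin(\vartheta/2),
\]
which increases by at least $2/\varrho$ along the arc. The real part of $\sin(\log w)$ is $\sin(\log\varrho)\cosh\vartheta$, which has constant sign. So the argument of $\sin^2(\log w)$ varies by less than $2\pi$. Hence $\re f$ has at least $2/(\pi\varrho)-3$ zeros on the arc. The coarea inequality for the function $|z|$ bounds the measure in question from below by
\[
\int_0^r\Big(\frac2{\pi\varrho}-3\Big)\,d\varrho=\infty .\qedhere
\]
\end{proof}

We now make $\re f$ the height function of a minimal surface, and attach further sheets along its boundary by Bj\"orling's formula. Let $\nu_0,\dots,\nu_m$ be as in \eqref{book}.

\begin{proposition}\label{sheets}
There are smooth maps $X^0,\dots,X^m$ from the half-disc $\{|z|<r_0,\ t\ge0\}$ to $\RR^{3+l}$ such that the following hold.
\begin{enumerate}
\item $X^j-(se_1+t\nu_j)$ is negligible.
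\item On $\{t=0\}$ the maps agree, and their unit conormals have sum zero.
\item $X^0$ is minimal, takes values in $\RR^3$, and has third component $\re f$.
\item For $j\ge1$, the mean curvature vector $H_j$ of $X^j$ is negligible and is supported in $\{2s^2\le t\le3s^2\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $D$ define
\[
\Psi(z)=\int_0^z\Big(1-\tfrac14f'^2,\ -i\big(1+\tfrac14f'^2\big),\ f'\Big)\,dz .
\]
Then $\Psi'\cdot\Psi'=0$, and $\Psi-(z,-iz,0)$ is negligible. So $X^0=\re\Psi$ is a conformal minimal immersion satisfying (1) and (3).

On $D'$, put $\Psi^*(z)=\overline{\Psi(\bar z)}$ and define the holomorphic maps
\[
\gamma=\tfrac12(\Psi+\Psi^*),\quad \tau=\gamma',\quad \mu=\tfrac i2(\Psi-\Psi^*)',\quad \lambda=\sqrt{\tau\cdot\tau},\quad \beta=\lambda^{-1}\tau\times\mu .
\]
Up to negligible terms, these equal $ze_1$, $e_1$, $e_2$, $1$ and $e_3$ respectively. On the real axis they are real, with $\gamma=X^0$, $\tau=\partial_sX^0$ and $\mu=\partial_tX^0$. There $\tau,\mu,\beta$ are mutually orthogonal and have length $\lambda$.

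Write $\nu_j=a_je_2+b_je_3+c_j$, with $c_j\in\{0\}\times\RR^l$, and put
\[
\mu_j=a_j\mu+b_j\beta+\lambda c_j .
\]
Then $\mu_0=\mu$, and $\sum_j\mu_j=0$ by \eqref{book}. On the real axis, $\mu_j$ is orthogonal to $\tau$ and has length $\lambda$. Thus $(\tau-i\mu_j)\cdot(\tau-i\mu_j)$ vanishes there, and hence on all of $D'$. For $j\ge1$ it follows that
\[
\hat X^j=\re\Big(\gamma-i\int_0^z\mu_j\,dz\Big)
\]
is a conformal minimal immersion of $D'$. On the real axis, $\hat X^j=\gamma$ and $\partial_t\hat X^j=\mu_j$. The difference $\hat X^j-(se_1+t\nu_j)$ is negligible. Finally set
\[
X^j=se_1+t\nu_j+\chi\big(t/4s^2\big)\big(\hat X^j-se_1-t\nu_j\big),
\]
where the last term is taken to be zero outside $D'$. The cut-off factor is moderate on $D'$, which gives (1). The map $X^j$ equals $\hat X^j$ where $t\le2s^2$ and is linear where $t\ge3s^2$. This gives (2) and (4).
\end{proof}

\section{Proofs of Main Results}

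\subsection{Proofs of Theorems 1 and 2}
We take $d=3$ for Theorem \ref{one} and $d=2$ for Theorem \ref{two}. Fix a small $\epsilon'>0$.

\step{1}{The two sheets.} The components $I_1,I_2,\dots$ of $\RR\setminus K$ are bounded intervals. Apply Proposition \ref{cross} to each $I_j$, making the $C^{k+j+1}$ norms of $u_{I_j}$ and $\alpha_{I_j}$ less than $2^{-j}\epsilon'$. The series
\[
u=\sum_ju_{I_j},\qquad \alpha_0=\sum_j\alpha_{I_j}
\]
converge in $C^\infty$, and their sums vanish to infinite order wherever $x_3\in K$. Over $\RR^2\times I_j$ only the $j$th terms are non-zero. Hence $\psi_0+d\alpha_0$ calibrates both $L_1=\Gamma(h)$ and $L_2=\Gamma(u)$.

The intersection $L_1\cap L_2$ consists of $K$ together with a sequence of transverse crossings $Z_j$, lying over points $x_j$. Every limit point of this sequence is in $K$. Conversely, since $K$ is nowhere dense, each point of $K$ is an endpoint, or a limit of endpoints, of the intervals $I_j$. So each point of $K$ is a limit of crossings. Over a neighbourhood of each $x_j$, we have $\alpha_0=0$ and both graphs have phase zero.

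\step{2}{Inserting the necks.} Choose balls $D_j=B^3_{r_j}(x_j)$ with disjoint closures, contained in these neighbourhoods, with $r_j\le\dist(x_j,K)/10$, and small enough for Proposition \ref{neck} to apply. This family is locally finite in $\RR^3\setminus K$.

Fix $j$, write $u_1=h$ and $u_2=u$, and let $M_t$, $\mathcal A$ and $u_{i,t}$ be as in Proposition \ref{neck} for the ball $D_j$. On $\mathcal A$ put
\[
\tilde u_i=u_i+\chi\big(|x-x_j|/r_j\big)(u_{i,t}-u_i),\qquad i=1,2 .
\]
Let $\tilde M_j$ be equal to $M_t$ over $B^3_{r_j/2}(x_j)$ and to $\Gamma(\tilde u_1)\cup\Gamma(\tilde u_2)$ over $\mathcal A$. Let $\varrho$ be the constant $\frac14\min_{\overline{\mathcal A}}|\nabla u_1-\nabla u_2|$, which is positive. For small $t$ we have $|\nabla\tilde u_1-\nabla\tilde u_2|\ge3\varrho$ on $\mathcal A$. So $\tilde M_j$ is a connected embedded submanifold, and it agrees with $L_1\cup L_2$ near $\partial D_j$.

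The phases of the graphs $\Gamma(\tilde u_i)$ are supported in $\{r_j/2\le|x-x_j|\le3r_j/4\}$ and tend to zero in $C^\infty$ as $t\to0$. By Lemma \ref{repair}, the form
\[
\alpha_j=\alpha[\tilde u_1,\varrho]+\alpha[\tilde u_2,\varrho]
\]
is compactly supported over $D_j$ and tends to zero in $C^\infty$ as $t\to0$. Each of its two terms vanishes near the other graph. Hence $\psi_0+d\alpha_j$ calibrates $\tilde M_j$.

Let $C_j$ be $\cur{\tilde M_j}$ minus the part of $\cur{L_1}+\cur{L_2}$ over $D_j$. It is a compactly supported cycle. Put
\[
\sigma_j=2^{-j}\min\{1,\dist(Z_j,K)\}^2 .
\]
By (3) of Proposition \ref{neck}, we may choose first $r_j$ and then $t$ so small that
\begin{equation}\label{small}
\spt C_j\subset B_{\sigma_j}(Z_j),\qquad \mathbf M(C_j)\le\sigma_j^3,\qquad \|\alpha_j\|_{C^{k+j+1}}\le2^{-j}\epsilon' .
\end{equation}

\step{3}{The metric and the current.} Define
\[
\psi=\psi_0+d\alpha_0+\sum_{j\ge1}d\alpha_j,\qquad g=g(\psi),\qquad T=\cur{L_1}+\cur{L_2}+\sum_{j\ge1}C_j .
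\]
The first series converges in $C^\infty$, and each of its terms vanishes near $K$. So $\psi$ is smooth and closed, and $\psi-\psi_0$ vanishes to infinite order on $K$. If $\epsilon'$ is small, $\psi$ takes values in $\cO$. Lemma \ref{metric} then shows that $\psi$ has comass one for $g$ and that conclusion (1) holds.

The second series converges in mass, so $T$ is a locally integral current without boundary. We have $T=\cur M$, where $M$ is obtained from $(L_1\cup L_2)\setminus K$ by replacing the part over each $D_j$ with $\tilde M_j$. All the crossings have been removed, so $M$ is a smooth embedded submanifold, and its closure is $M\cup K$. Over $D_j$ we have $\psi=\psi_0+d\alpha_j$, and elsewhere $\psi=\psi_0+d\alpha_0$. Thus $\psi$ calibrates $M$. This proves (2).

\step{4}{Tangent cones.} Let $Y\in K$ and $\rho<1/2$. If $\spt C_j$ meets $B_\rho(Y)$, then $\dist(Z_j,K)\le2\rho$, by \eqref{small}. The total mass of these cycles is therefore $O(\rho^6)$. So $T$ has the same tangent cone at $Y$ as $\cur{L_1}+\cur{L_2}$, namely
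\[
\cur{T_YL_1}+\cur{T_YL_2}.
\]
Since $u$ vanishes to infinite order at $Y$, we have $T_YL_2=P$. The plane $T_YL_1$ is $P$ if $d=3$ and $P'$ if $d=2$. This proves (5) in both theorems.

\step{5}{Topology.} Let $Y\in K$ and $\rho>0$. Choose $\sigma$ so that the part of $M$ over $B^3_{2\sigma}(Y)$ lies in $B_\rho(Y)$. Infinitely many of the balls $D_j$ are contained in $B^3_\sigma(Y)$. Call them $D'_0,D'_1,\dots$, and write $M'_j$ for the part of $M$ over $D_j'$. Let $S_j\subset M_j'$ be the part of the graph $\Gamma(\tilde u_1)$ over the sphere concentric with $D'_j$ and of half its radius.

For $j\ge1$, join $\partial D'_0$ to $\partial D'_j$ by a path in $B^3_\sigma(Y)\setminus K$. It meets only finitely many of the balls $D_i$, and each of these is contained in $B^3_{2\sigma}(Y)$. By detouring along their boundaries we obtain a path in $B^3_{2\sigma}(Y)$ that avoids $K$ and all the open balls $D_i$. Lift this path to $L_1$ and to $L_2$. Join the ends of the two lifts through $M'_0$ and $M'_j$, which are connected. The result is a loop $\ell_j$ in $M\cap B_\rho(Y)$.

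If $i\ge1$ and $i\ne j$, then $\ell_j$ does not meet $S_i$. The sphere $S_j$ separates the two boundary components of $M'_j$, and $\ell_j$ runs once from one of them to the other. So, with suitable orientations, $\ell_j\cdot S_i=\delta_{ij}$ for $i,j\ge1$. This proves (4).

The same detours show that $\RR^3\setminus(K\cup\bigcup_iD_i)$ is connected, and hence that $M$ is connected. Finally, no point of $K$ is regular. Indeed, near a regular point $M$ would be a smooth three-ball with a nowhere dense closed subset of a line removed. The spheres in such a manifold all separate it, whereas the $S_j$ do not. This proves (3). \qed

\subsection{Proof of Theorem 3}
Let $\Sigma_j$ be the image of the map $X^j$ of Proposition \ref{sheets}. In a small enough ball about $0$ these are smooth embedded surfaces with a common boundary, and conclusion (1) holds.

Let $j\ge1$, and let $z\ne0$ be a small point of the support of $H_j$, so that $t$ is comparable to $s^2$. The vectors $\nu_i$ are distinct and $\nu_j\ne\pm e_2$. By (1) of Proposition \ref{sheets}, the point $X^j(z)$ is at distance at least $c_1s^2$ from $\Pi$ and from all the other sheets, for some $c_1>0$. Write nearby points as $X^j(z)+y$, with $y$ normal to $\Sigma_j$, and define
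\[
\varphi_j\big(X^j(z)+y\big)=\tfrac12\,\chi\Big(\frac{2|y|}{c_1s^2}\Big)\,\langle y,H_j(z)\rangle .
\]
Extend $\varphi_j$ by zero. Since $H_j$ is negligible and the cut-off factor is moderate, $\varphi_j$ is smooth and vanishes to infinite order at $0$. Away from $0$, it vanishes near $\Pi$ and near the other sheets. Along $\Sigma_j$, the normal part of its gradient is $\frac12H_j$.

Put $\varphi=\sum_{j\ge1}\varphi_j$. A surface with Euclidean mean curvature vector $H$ has mean curvature vector $e^{-2\varphi}(H-2(\nabla\varphi)^\perp)$ in the metric $e^{2\varphi}g_0$. So $\Pi$ and all the $\Sigma_j$ are minimal in this metric. A conformal change multiplies all the unit conormals at a boundary point by the same factor, and so their sum remains zero. This proves (2).

If $t>0$ and $\re f(z)=0$, then $X^0(z)$ lies on both $\Pi$ and $\Sigma_0$. These surfaces do not coincide near that point, because $\re f$ is a non-constant harmonic function. So the point is singular. As $X^0$ is bi-Lipschitz near $0$, conclusion (3) follows from Lemma \ref{nodal}.

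At $z=ie^{-j\pi}$ we have $f=f'=0$, so $\Sigma_0$ is tangent to $\Pi$ at $X^0(z)$. For large $j$ no other sheet passes through this point. This proves (4). \qed

\subsection{Proofs of the Corollaries}
For Corollary \ref{corone}, apply Theorem \ref{one} with $K$ of positive length. In the product metric on $\RR^6\times\RR^{n-3}\times\RR^{l}$, for any $l\ge0$, the current $T\times\cur{\RR^{n-3}}\times\cur0$ is calibrated by $\psi\wedge dy_1\wedge\dots\wedge dy_{n-3}$. Its singular set is $K\times\RR^{n-3}$. The loops $\ell_j$, translated in the $\RR^{n-3}$ directions, remain independent in $H_1(M\times\RR^{n-3})$.

For Corollary \ref{cortwo}, take the product of the varifold of Theorem \ref{three} with $\RR^{n-2}$, again in the product metric. Conclusions (3) and (4) of that theorem give the two statements about measure. To obtain a hypersurface, take $l=0$ and three vectors $\nu_j$ at angles of $2\pi/3$.

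To obtain a graph, take $l=1$ and let $\nu_0,\dots,\nu_3$ be the vertices of a regular tetrahedron in $e_1^\perp$. The unit vector $\nu$ in the direction of $\nu_0+\nu_1$ has inner product $1/\sqrt3$ with $\nu_0$ and $\nu_1$, and $-1/\sqrt3$ with $\nu_2$ and $\nu_3$. Project onto the span of $e_1$ and $\nu$. Near $0$, the sheets $\Sigma_0$ and $\Sigma_1$ are Lipschitz graphs over one side of the projected boundary curve, and $\Sigma_2$ and $\Sigma_3$ are Lipschitz graphs over the other. All four agree over the curve, so together they form a two-valued Lipschitz graph. The plane $\Pi$ is spanned by $e_1$ and $\nu_0$, so it is a linear graph, and it supplies the third value. \qed

\end{document}
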